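\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\mbar}{\overline{\mathcal M}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\wt}{\widetilde}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newcommand{\bpf}{\noindent{\it Proof. }}
\newcommand{\epf}{\qed\vspace{10pt}}

\title{Incidence numbers of space curves of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the smooth curves in $\PP^3$, of every degree and every genus, that meet general points and curves of a fixed surface of degree at most three. Examples are points of a quadric, or points and lines in three planes. The answer is a triangular transform of logarithmic Gromov--Witten invariants, and the same formula holds on log Fano threefolds with free log anticanonical system. We also count the smooth curves of degree $d$ and genus $g$ through $2d$ general points of $\PP^3$, for all $d$ and all $g\le 30$, and show that the formula fails in genus $31$.
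\end{abstract}
\maketitle

\section{Introduction}

How many curves of degree $d$ and genus $g$ in $\PP^r$ meet a given collection of linear spaces? This question, with its variant for tangent hyperplanes, goes back to Zeuthen and Schubert. In the plane, Caporaso and Harris \cite{CH} solved the incidence problem in every genus. In higher dimension, the published answers that hold in all degrees concern low genus. Rational curves were treated in \cite{P1}, elliptic curves in $\PP^3$ in \cite{V1}, and all characteristic numbers of elliptic curves in $\PP^r$ by Nguyen \cite{N}. Koyama \cite{K} has recently compared virtual and actual counts of elliptic curves in toric threefolds.

In $\PP^3$ there is a candidate for the answer in every genus. Pandharipande \cite{P2} showed that, under ideal transversality hypotheses, the numbers of curves are the coefficients of the Gromov--Witten series in the variable $2\sin(u/2)$. He observed that the hypotheses hold in genus at most $2$ and fail in genus $3$, where plane quartics move in dimension $17$ instead of $16$. Zinger \cite{Z} proved that the coefficients count curves for a generic almost complex structure, but those curves are not algebraic. For the standard structure, the space of curves has components of excess dimension, and its singularities are arbitrarily bad \cite{V2}.

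In this paper we solve two families of problems in higher genus. For the first, fix a surface $D\subset\PP^3$ of degree at most $3$ with simple normal crossings, and impose $4d$ conditions by general points and curves of $D$. Theorem \ref{main} shows that, \emph{for all $d$ and $g$}, the connected solutions transverse to $D$ are smooth, unobstructed and finite in number, and that their numbers $N_g$ satisfy
$$\sum_h \GW_h\,u^{2h-2+4d}=\sum_g N_g\,\big(2\sin(u/2)\big)^{2g-2+4d}.$$
Here the $\GW_h$ are logarithmic Gromov--Witten invariants of $(\PP^3,D)$, which are computable for a smooth quadric, a smooth cubic, or a union of planes. No Brill--Noether hypothesis is made, and curves whose genus is of order $d^{3/2}$ do occur. The theorem holds for every threefold pair with $-(K_X+D)$ ample and globally generated. For a quadric it counts the curves through $2d$ general points of the quadric, whose existence was studied in \cite{EH,Pe,L}.

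The second family has conditions in general position. Theorem \ref{points} shows that Pandharipande's formula counts the smooth curves through $2d$ general points of $\PP^3$, \emph{for all $d$ and all $g\le30$}. The bound is exact. We do not solve the full problem of characteristic numbers: tangency conditions, lines in general position, and $r\ge4$ are not treated here.

Our approach is not to control the dimension of a family of curves, but only the dimension swept out by its intersection with $D$. Choose $S$ so that $D+S$ is anticanonical. By the residue theorem, the intersection points with $D+S$ move in an isotropic family. This is a familiar principle for anticanonical surfaces \cite{DT}, and Parker \cite{Pa2} established it for stable maps to log Calabi--Yau threefolds. It bounds the dimension of the boundary data, but does not exclude families of excess dimension. What we add is the analysis of equality when $S$ is free to move. If the points on $D$ alone attain the bound, then the curve is smooth and unobstructed, and no multiple cover or component in $D$ occurs. Only contracted components remain, and \cite{P2} gives their contribution. For the second theorem we bound the number of general points on a curve by means of its normal bundle, in the spirit of Perrin \cite{Pe}.

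Section 2 fixes notation. Section 3 contains the residue relation and its consequence for reduced curves. We count curves with constraints on $D$ in Section 4, and curves through general points in Section 5. Section 6 gives numerical examples.

\section{Definitions and Notations}

We work over $\CC$.

\subsection{The pair $(X,D)$.}
Let $X$ be a smooth projective threefold, and $D=\bigcup_a D_a$ a simple normal crossing divisor with irreducible components $D_a$. We assume throughout that
$$A=-(K_X+D)\quad\text{is ample and globally generated.}$$
For $X=\PP^3$ this means $\deg D\le3$. Another example is a smooth cubic threefold with a smooth hyperplane section. Fix a nonzero curve class $\beta$ with all $D_a\cdot\beta\ge0$, and put
$$n=D\cdot\beta,\qquad v=-K_X\cdot\beta=n+A\cdot\beta .$$
Choose labels $a(1),\dots,a(n)$ in which each $a$ occurs $D_a\cdot\beta$ times, and let $E=\prod_i D_{a(i)}$. We say that a reduced curve is \emph{transverse} to $D$ if it meets $D$ only at points where both are smooth and have different tangent directions.

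\subsection{Stable logarithmic maps.}
Let $\mbar_h(X|D,\beta)$ be the stack of basic stable logarithmic maps $f:\Sigma\to X$ of class $\beta$, with $\Sigma$ connected of genus $h$ \cite{AC,GS}. There are $n$ marked points, and $p_i$ has contact order $1$ with $D_{a(i)}$ and $0$ with the other components. This stack is proper and has an evaluation map $\ev$ to $E$. Its virtual dimension is $v$. Its obstruction theory, relative to the stack of logarithmic curves, is given by $R\pi_*f^*T$, where $T=T_X(-\log D)$.

We use two standard facts about such a map. Let $Q$ be the sharp monoid of its base, and $y_a$ a local equation of $D_a$.
\begin{itemize}
\item[(L1)] On each component $\Sigma'$ of $\Sigma$, the equation $y_a$ has a generic class $\varphi_a(\Sigma')\in Q$. A smooth point of $\Sigma$ on $\Sigma'$, other than a $p_i$ with $a(i)=a$, maps to $D_a$ if and only if $\varphi_a(\Sigma')\neq0$.
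\item[(L2)] Each marked point and each branch of a node has a contact order with $D_a$. The orders at the two branches of a node are opposite. Their sum over a component is the degree of $f^*\cO(D_a)$ there. On a component not mapped into $D_a$, they are the intersection multiplicities.
\end{itemize}

\subsection{The constraints.}
A \emph{constraint} is a product $\Delta=\prod_i\Delta_i\subset E$ of codimension $v$. Each $\Delta_i$ is either a general point of $D_{a(i)}$, a general curve in a base point free linear system on $D_{a(i)}$, or all of $D_{a(i)}$. The universal family of such products is smooth over $E$. So, by the usual Bertini argument, a general $\Delta$ avoids any given subvariety of dimension less than $v$, and is transverse to any given morphism from a smooth variety. Put
$$\GW_h(\beta,\Delta)=\int_{[\mbar_h(X|D,\beta)]^{\vir}}\ev^*[\Delta].$$
A \emph{solution} is a connected reduced curve $C$ of class $\beta$, transverse to $D$, with an ordering $p_1,\dots,p_n$ of $C\cap D$ such that $p_i\in\Delta_i$. Let $N_g(\beta,\Delta)$ be the number of solutions of geometric genus $g$.

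\subsection{Degenerate contributions.}
Let $C$ be a smooth connected curve of genus $g$ and class $\beta$, with $H^1(N_C)=0$. Pandharipande \cite[Theorem 3 and Sections 2.3, 3]{P2} proved that
\begin{equation}\label{deg}
\sum_{h\ge g}u^{2h-2g}\int_{[\mbar_h(C,[C])]^{\vir}}c_{2h-2g}(R^1\pi_*f^*N_C)=\Big(\frac{\sin(u/2)}{u/2}\Big)^{2g-2+v}.
\end{equation}
If $C$ is a transverse solution of a set of incidence conditions in $X$, then \eqref{deg} is also the contribution to the ordinary Gromov--Witten invariants of the maps with image $C$.

\section{The residue relation}

\begin{lemma}\label{res}
Let $\Sigma$ be a projective nodal curve, possibly disconnected, and $P$ an effective divisor supported at smooth points. Let $N$ be a coherent sheaf that is locally free of rank $2$ near $P$, and let $\theta:\bigwedge^2N\to\omega_\Sigma(P)$ be a homomorphism that is an isomorphism near $P$. Then
$$\langle s,t\rangle=\sum_{x\in P}\operatorname{Res}_x\theta(s\wedge t)$$
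is a symplectic form on $H^0(N|_P)$, and the image of $H^0(N)$ is isotropic. In particular this image has dimension at most $\deg P$.
\end{lemma}
\bpf At a point of multiplicity $m$ in $P$, choose a local basis with $\theta(e_1\wedge e_2)=z^{-m}dz$. Then $z^ke_1$ and $z^{m-1-k}e_2$, for $0\le k<m$, form a symplectic basis of the local summand. The isotropy is the residue theorem. \epf

We will twice use the following observation on double points. Suppose that a family of immersions $\nu_b$ has distinct holomorphic sections $x(b),x'(b)$ with $\nu_b(x(b))=\nu_b(x'(b))$. Choose a nonzero covector at this point of $X$ that kills both tangent lines. It takes the same value at $x$ and $x'$ on every section of the normal bundle $N$ that comes from the family. Hence
\begin{equation}\label{double}
\text{the sections coming from the family do not span } N|_x\oplus N|_{x'}.
\end{equation}

\begin{proposition}\label{reduced}
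Let $B$ be a smooth irreducible variety. Let $\nu_b:\wt C_b\to C_b\subset X$, for $b\in B$, be a family of normalizations of reduced curves of class $\beta$ that are transverse to $D$. Suppose that the points $C_b\cap D$ define a map $B\to E$ whose image has dimension at least $v$. Then for general $b$ the curve $C_b$ is smooth, and its normal bundle satisfies $H^0(N(-D))=H^1(N)=0$.
\end{proposition}
\bpf Fix a general $b$ and drop it from the notation. Let $R$ be the divisor of zeros of $d\nu$. The quotient $N=\nu^*T_X/T_{\wt C}(R)$ is a vector bundle of rank $2$. By hypothesis, the composition
\begin{equation}\label{rank}
T_bB\to H^0(N)\to H^0(N|_{\nu^*D})=\bigoplus_iT_{p_i}D
\end{equation}
has rank at least $v$.

Let $S\in|A|$ contain no component of $C$. Since $|A|$ defines a finite morphism, such an $S$ can be chosen through any given point of $X$. We have
$$\textstyle\bigwedge^2N\cong\omega_{\wt C}(\nu^*D+\nu^*S-R).$$
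Apply Lemma \ref{res} with $P$ the positive part of $\nu^*D+\nu^*S-R$. As $R$ is disjoint from $\nu^*D$, we have $P\ge\nu^*D$, so \eqref{rank} gives $\deg P\ge v$. If $R$ were nonzero, we could take $S$ through the image of a point of $R$ and get $\deg P<n+A\cdot\beta=v$. So $\nu$ is an immersion, and $P=\nu^*D+\nu^*S$.

The restrictions of $H^0(N)$ to $P$ and to $\nu^*D$ now both have rank $v$, so they have the same kernel. Thus every section of $N(-D)$ vanishes on $\nu^*S$. A general $S$ meets every component of $C$ and avoids any given finite set. Therefore $H^0(N(-D))=0$.

Since $N^\vee\otimes\omega_{\wt C}\cong N(-D-A)$, Serre duality gives $H^1(N(-A))=0$, and hence $H^1(N)=0$. So $h^0(N)=\chi(N)=v$, and $T_bB\to H^0(N)$ is onto by \eqref{rank}. Moreover $H^0(N)\to H^0(N|_{\nu^*S})$ is onto for every $S$ as above.

Suppose finally that $\nu$ is not injective. As $b$ is general, some double point persists in a neighbourhood of $b$. Taking $S$ through it contradicts \eqref{double}. \epf

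\begin{example}
Plane quartics do not interfere with constraints on a quadric or a cubic, but they do on a quartic surface.
\end{example}
\bpf Here $v=16$. Let $D\subset\PP^3$ be smooth of degree $k\in\{2,3,4\}$. The intersection of a plane quartic with $D$ depends on the plane, and on a divisor in $|\cO(4)|$ on the corresponding plane section of $D$. This gives $17-\binom{6-k}{2}$ parameters, that is, $11$, $14$ and $16$. For $k=4$ the bound $v$ is attained by an obstructed family, so Proposition \ref{reduced} fails when $A$ is trivial. \epf

\section{Incidence numbers with constraints on a surface}

Call a stable logarithmic map \emph{simple} if the cycle $f_*[\Sigma]$ is a smooth connected curve $C$, transverse to $D$ at the $n$ distinct points $f(p_i)$, with $H^0(N_C(-D))=H^1(N_C)=0$. A simple map may contract components of any genus.

\begin{proposition}\label{simple}
For each $h$ there is a closed subset $Z_h\subset E$ of dimension less than $v$ such that every $f\in\mbar_h(X|D,\beta)$ with $\ev(f)\notin Z_h$ is simple.
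\end{proposition}
\bpf By Noetherian induction it suffices to show the following: if $W$ is an irreducible closed substack with $\dim\ev(W)\ge v$, then a general point of $W$ is simple. Choose a smooth irreducible variety $B$ dominating $W$. We may assume that over $B$ the combinatorial type is constant, the normalized components of the source form smooth families, and the logarithmic structure of the base is $\cO_B^*\oplus Q$. Let $f:\Sigma\to X$ be the map at a general point $b\in B$.

\medskip
\noindent\emph{Step 1: an isotropic subspace.} Choose $S\in|A|$ general with respect to $f$. Then $S$ avoids the images of the nodes, the marked points and the contracted components, and $f^*S$ consists of $A\cdot\beta$ distinct points $x_j$. The divisor $P=\sum p_i+\sum x_j$ has degree $v$.

Let $T_\Sigma=\omega_\Sigma(\sum p_i)^\vee$ be the logarithmic tangent bundle of $\Sigma$, and let $N$ be the cokernel of $df:T_\Sigma\to f^*T$. Let $\Omega$ be the rational section of $\bigwedge^3T^\vee=A^{-1}$ with divisor $-S$. Since $T_\Sigma$ is a line bundle, the formula $\theta(s\wedge t)=\Omega(s,t,df(\cdot))$ does not depend on the local lifts of $s$ and $t$ to $f^*T$. It defines $\theta:\bigwedge^2N\to\omega_\Sigma(P)$.

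The map $df$ does not vanish at $x_j$, because $f^*S$ is reduced. At $p_i$ it sends $z\partial_z$ to $y_{a(i)}\partial_{y_{a(i)}}$, because of the contact orders. So $N$ and $\theta$ satisfy the hypotheses of Lemma \ref{res}.

Every logarithmic tangent vector of $B$ at $b$ gives a section of $N$. Indeed, first order deformations of logarithmically smooth curves are locally trivial, so the deformation of $f$ is locally a section of $f^*T$, well defined modulo $T_\Sigma$. The logarithmic tangent space is $T_bB\oplus\operatorname{Hom}(Q,\CC)$. Choose $\tau:Q\to\mathbb N$ positive on all nonzero elements, and let $\varepsilon\in H^0(N)$ be the corresponding section. On a component $\Sigma'$, away from the nodes, it is represented by
\begin{equation}\label{eps}
\varepsilon=\sum_a\tau(\varphi_a(\Sigma'))\,y_a\partial_{y_a}.
\end{equation}
By (L1), this vector has image zero in $f^*T_X$.

Let $\Lambda\subset H^0(N|_P)$ be spanned by $\varepsilon$ and the image of $T_bB$. It is isotropic, so $\dim\Lambda\le v$. The map $T\to T_X$ induces $\rho:\Lambda\to\bigoplus_iT_{f(p_i)}X$. This map kills $\varepsilon$, and on $T_bB$ it is the differential of $\ev$, which has rank at least $v$. It follows that $\dim\Lambda=v$, that $\rho$ is injective, and that $\varepsilon$ vanishes on $P$.

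\medskip
\noindent\emph{Step 2: no curve lies in $D$.} Let $\Sigma'$ be a component that is not contracted. It contains some $x_j$, since $A$ is ample. At $x_j$ the vector \eqref{eps} is a multiple of $df(\partial_z)$. The first has image zero in $T_X$ and the second does not, so \eqref{eps} is zero at $x_j$. Hence all $\varphi_a(\Sigma')$ vanish, and $\Sigma'$ is not mapped into $D$.

Next let $\Sigma'$ be the component containing $p_i$. At $p_i$ the vector \eqref{eps} is a multiple of $y_{a(i)}\partial_{y_{a(i)}}$. So $\varphi_a(\Sigma')=0$ for $a\ne a(i)$, and $f(p_i)$ is a smooth point of $D$ by (L1).

We may now identify $N|_{p_i}$ with $T_{f(p_i)}D$, and $N|_{x_j}$ with $T_{f(x_j)}S$. The symplectic forms become the Poincar\'e residues of $\Omega$ along $D$ and $S$. The points $x_j$ extend to holomorphic sections near $b$, and $\Lambda$ is the image of the differential of $b'\mapsto\big(f_{b'}(p_i),f_{b'}(x_j)\big)$.

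\medskip
\noindent\emph{Step 3: no coincidences.} Suppose that two of the $p_i$, or two of the $x_j$, have the same image for all $b'$ near $b$. Then $\Lambda$ lies in the corresponding diagonal of $H^0(N|_P)$. The two summands carry the same form, so this diagonal is symplectic of dimension $2v-2$. This contradicts $\dim\Lambda=v$.

As $b$ is general, it follows that the points $f(p_i)$ are distinct. It also follows that the cycle $f_*[\Sigma]$ is reduced. Otherwise it has a multiple component for all $b'$ near $b$. That component meets $S$, so for each $b'$ two of the $x_j$ have the same image. There are finitely many pairs, so one pair would do this for all $b'$.

\medskip
\noindent\emph{Step 4: conclusion.} Write $f_*[\Sigma]=[C]$. For $q\in D_a$, sum the relation of (L2) over the components contracted to $q$. The result is that the intersection multiplicity of $C$ and $D_a$ at $q$ equals the number of $i$ with $a(i)=a$ and $f(p_i)=q$. By Steps 2 and 3, the curve $C$ is therefore transverse to $D$, and meets it at the points $f(p_i)$. Now apply Proposition \ref{reduced} to the normalizations of the components that are not contracted. The curve $C$ is connected because $\Sigma$ is, so $f$ is simple. \epf

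The simple maps with a given image still form a stack of large dimension. We evaluate its contribution next.

\begin{lemma}\label{contribution}
Let $(C,p_1,\dots,p_n)$ be a smooth solution of genus $g$ with $H^1(N_C)=0$. Suppose that
\begin{equation}\label{trans}
H^0(N_C)\to\bigoplus_iT_{p_i}D/T_{p_i}\Delta_i
\end{equation}
is an isomorphism. Then the maps in $\ev^{-1}(\Delta)$ that lie over this solution contribute to $\GW_h(\beta,\Delta)$ the coefficient of $u^{2h-2g}$ in \eqref{deg}.
\end{lemma}
\bpf Put $P=\sum p_i$. The embedding of $(C,P)$ in $(X,D)$ is strict, so $M_C=\mbar_h(C|P,[C])$ is a closed substack of $\ev^{-1}(\Delta)$. Its points are the maps in question. Each of them has connected fibres over $C$, so $H^0(\Sigma,f^*N_C)=H^0(C,N_C)$.

We claim that $M_C$ is also open; the argument is that of \cite[Proposition 1]{P2}. Take a deformation of $f$ in $\ev^{-1}(\Delta)$ over an Artinian ring with maximal ideal $\mathfrak m$, and suppose that it factors through $C$ modulo $\mathfrak m^k$. The obstruction to factoring modulo $\mathfrak m^{k+1}$ lies in $H^0(\Sigma,f^*N_C)\otimes\mathfrak m^k/\mathfrak m^{k+1}$. Its value at $p_i$ is tangent to $\Delta_i$, so it vanishes by \eqref{trans}. The claim follows by induction on $k$.

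By transversality we have an exact sequence
$$0\to T_C(-\log P)\to T|_C\to N_C\to0.$$
Together with \eqref{trans}, it shows that the obstruction theory induced on $M_C$ from $\ev^{-1}(\Delta)$ differs from its own by $R^1\pi_*f^*N_C$. This is a vector bundle of rank $2h-2g$. So the contribution is
\begin{equation}\label{rel}
\int_{[\mbar_h(C|P,[C])]^{\vir}}c_{2h-2g}(R^1\pi_*f^*N_C).
\end{equation}

By \cite{AMW}, we may compute \eqref{rel} with relative stable maps. Degenerate $C$ to the union of $C$ with a rational tail at each $p_i$, and pull $N_C$ back to the family. Apply the degeneration formula \cite{Li} to the integral in \eqref{deg}. Each tail is covered with degree one. If the part of the source over a tail has genus $k$, then it contributes a summand $(\mathbb E^\vee)^{\oplus2}$ to $R^1\pi_*f^*N_C$, where $\mathbb E$ is the Hodge bundle. Its Euler class is $\lambda_k^2$, which vanishes for $k>0$ by Mumford's relation. A tail of genus $0$ contributes the factor $1$. So \eqref{rel} equals the integral in \eqref{deg}. \epf

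\begin{theorem}\label{main}
Let $(X,D)$ be as in Section 2, and let $\Delta$ be a general constraint. Then there are finitely many solutions. Each of them is a smooth curve with $H^0(N_C(-D))=H^1(N_C)=0$, and occurs with multiplicity one. Their numbers are determined by
\begin{equation}\label{formula}
\sum_{h\ge0}\GW_h(\beta,\Delta)\,u^{2h-2+v}=\sum_{g\ge0}N_g(\beta,\Delta)\,\big(2\sin(u/2)\big)^{2g-2+v}.
\end{equation}
\end{theorem}
\bpf Every solution is the image of a stable logarithmic map: normalize it, and glue the components along a tree of points outside $D$. The genus of this map is bounded in terms of $\beta$. Fix an integer $H$ above this bound, and take $\Delta$ disjoint from $Z_0,\dots,Z_H$. By Proposition \ref{simple}, all maps of genus at most $H$ in $\ev^{-1}(\Delta)$ are simple. So all solutions are smooth and have the stated vanishing.

The smooth curves of class $\beta$ with $H^1(N_C)=0$, transverse to $D$ and with ordered intersection points, form a smooth variety of dimension $v$. A general $\Delta$ is transverse to its map to $E$. Hence there are finitely many solutions, each satisfying \eqref{trans}, and their number does not depend on the general $\Delta$. For $h\le H$, the stack $\ev^{-1}(\Delta)$ is the disjoint union of the stacks $M_C$. Lemma \ref{contribution} gives \eqref{formula} up to genus $H$, and $H$ is arbitrary. \epf

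Formula \eqref{formula} is triangular, so it expresses $N_g$ through $\GW_0,\dots,\GW_g$. In $\PP^3$ we obtain the following counts, for all $d$ and $g$.

\medskip
\noindent{\bf 1)} Let $D$ be a smooth quadric. Then $n=2d$ and $v=4d$, so every $\Delta_i$ is a point. The number $N_g$ counts the smooth curves of degree $d$ and genus $g$, not contained in $D$, through $2d$ general points of $D$.

\smallskip
\noindent{\bf 2)} Let $D$ be a smooth cubic. We may impose $k$ points and $4d-2k$ moving curves of $D$, such as conics, twisted cubics or plane sections, whenever $d\le k\le2d$.

\smallskip
\noindent{\bf 3)} Let $D$ be the union of three general planes. Take $k_a$ general points and $l_a$ general lines in the plane $D_a$, with $k_a+l_a\le d$ and $\sum(2k_a+l_a)=4d$. Then $N_g/\prod_a(d-k_a-l_a)!$ is the number of smooth curves of degree $d$ and genus $g$ that are transverse to $D$ and meet these points and lines at distinct points.

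\medskip
The left side of \eqref{formula} is known in each case. For smooth $D$, Maulik and Pandharipande \cite[Theorem 2]{MP} reconstruct it effectively from the ordinary descendant invariants of $\PP^3$ and $D$. These are given by localization \cite{GP}, since $D$ is deformation equivalent to a toric surface. In the third case the pair is toric, and Maulik and Ranganathan \cite[Theorem B]{MR} determine its primary invariants by degeneration from those of a line through two points. See also Parker's tropical formula \cite{Pa1}.

\section{Curves through general points}

We now take $2d$ general points of $\PP^3$. Let $\GW_{h,d}$ be the ordinary Gromov--Witten invariant of genus $h$ and degree $d$ with $2d$ point insertions, which is computed by localization \cite{GP}. Define $n_{g,d}$ by
$$\sum_h\GW_{h,d}\,u^{2h-2+4d}=\sum_gn_{g,d}\,\big(2\sin(u/2)\big)^{2g-2+4d}.$$

\begin{lemma}\label{genus}
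An integral curve of degree $e\le15$ that contains $2e$ general points of $\PP^3$ has arithmetic genus $p_a<2e$.
\end{lemma}
\bpf This is clear for a line. Otherwise the curve is not planar, and for $e\le11$ Castelnuovo's bound gives $p_a\le(e-2)^2/4<2e$.

Let $12\le e\le15$. The curve lies on no cubic surface, as it contains more than $19$ general points. Laudal's lemma \cite{GrP} says that an integral curve of degree greater than $k^2+1$ lies on a surface of degree $k$ if its general plane section lies on a curve of degree $k$. So the Hilbert function $\eta$ of a general plane section has $\eta(1)=3$, $\eta(2)=6$ and $\eta(3)=10$. By \cite[Chapter 3]{H},
$$\eta(k+l)\ge\min\{e,\ \eta(k)+\eta(l)-1\},\qquad p_a\le\sum_{k\ge1}(e-\eta(k)).$$
Hence $\eta(4)\ge12$ and $\eta(5)=e$, so $p_a\le4e-31<2e$. \epf

\begin{proposition}\label{regular}
Let $\nu:\wt C\to\PP^3$ be the normalization of an integral curve of degree $e\le d$ and geometric genus $g\le31$. Suppose that points $x_1,\dots,x_m$ of $\wt C$ map to $m\ge2e$ of the given general points. Then $m=2e$, the map $\nu$ is an immersion, and its normal bundle satisfies $H^0(N(-\sum x_i))=H^1(N)=0$. If $g\le30$, then $\nu$ is an embedding.
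\end{proposition}
\bpf Define $R$ and $N$ as in the proof of Proposition \ref{reduced}, so that $\chi(N)=4e-\deg R$. Stratify the finitely many spaces of pointed maps involved, and apply generic smoothness to their evaluation maps. As the points are general,
\begin{equation}\label{onto}
H^0(N)\to\bigoplus_iN|_{x_i}\quad\text{is onto.}
\end{equation}

Let $F$ be an effective divisor with $H^1(N(-F))\ne0$. Then there is a nonzero map $N\to\omega_{\wt C}(F)$, whose image is a line bundle $L$. By \eqref{onto}, the map $H^0(L)\to\bigoplus_iL|_{x_i}$ is onto. Therefore
\begin{equation}\label{bound}
h^0(\omega_{\wt C}(F))\ge m\ge2e.
\end{equation}
For $F=0$ this gives $2e\le g\le31$, so $e\le15$, and Lemma \ref{genus} is contradicted. Thus $H^1(N)=0$. Now \eqref{onto} gives $2m\le4e-\deg R$. So $m=2e$, $R=0$, and \eqref{onto} is an isomorphism. In particular the space of pointed maps is smooth at $\nu$ and \'etale over $(\PP^3)^m$.

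Suppose that $g\le30$ and that $\nu$ is not injective. The points are general, so some double point $\nu(x)=\nu(x')$ persists in all nearby maps. By \eqref{double}, we have $H^1(N(-x-x'))\ne0$, and \eqref{bound} gives $2e\le g+1\le31$. Then $e\le15$ and $p_a\ge g+1\ge2e$, which again contradicts Lemma \ref{genus}. \epf

\begin{theorem}\label{points}
For every $d\ge1$ and every $g\le30$, there are exactly $n_{g,d}$ integral curves of degree $d$ and geometric genus $g$ through $2d$ general points of $\PP^3$. They are all smooth and occur with multiplicity one. On the other hand, $n_{31,16}$ is strictly larger than the number of smooth curves of degree $16$ and genus $31$ through $32$ general points.
\end{theorem}
\bpf Take a stable map of degree $d$ and genus at most $31$ through the points, and let $e_j$ be the degrees of the components $C_j$ of its image. By Proposition \ref{regular}, $C_j$ contains at most $2e_j$ of the points. Hence $\sum e_j=d$, each $C_j$ contains exactly $2e_j$ points, and these sets of points are disjoint.

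Two such components do not meet. Indeed, the pairs of pointed curves given by Proposition \ref{regular} form a variety that is \'etale over the space of their points. The pairs that meet form a nowhere dense closed subset, because one curve can be moved by $\mathrm{PGL}_4$. So this subset does not dominate. The image is connected, so it is a single integral curve, covered with degree one.

If this curve has geometric genus at most $30$, it is a smooth transverse solution, and it contributes the series \eqref{deg}. If it has geometric genus $31$, the stable map is its normalization, which is a reduced unobstructed point and contributes $1$. This proves the first statement. It also shows that $n_{31,d}$ counts all the integral solutions of geometric genus $31$.

It remains to find a singular one with $d=16$. Fix points $q_1\neq q_2$. Let $F_1$ be a general quartic form that is singular at $q_1$ and vanishes at $q_2$. Choose $F_2$ likewise, with the two points exchanged. By Bertini's theorem, $C=\{F_1=F_2=0\}$ is integral and has exactly two singular points, both nodes. Its degree is $16$ and its geometric genus is $33-2=31$.

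Pencils of quartics depend on $66$ parameters. Each node is at most one condition, so the pencils whose base curve has two nodes form a family of dimension at least $64$ at $C$. A tangent vector to this family is a pair $(G_1,G_2)\in H^0(\cO_C(4))^{\oplus2}$ with $G_1(q_1)=G_2(q_2)=0$. Since $h^0(\cO_C(4))=33$, no nonzero such pair vanishes at $32$ general points of $C$. So the family of these curves with $32$ marked points has dimension at least $96$, and its map to $(\PP^3)^{32}$ has an isolated point in a fibre. This map is therefore dominant. \epf

\section{Numerical examples}

Let $D\subset\PP^3$ be a smooth quadric. Write $q_{g,d}$ for the number in Theorem \ref{main}, which counts the curves not contained in $D$ through $2d$ general points of $D$. The next proposition shows that the theorem has content far outside the Brill--Noether range. The determinantal curves in it were used for this purpose by Ellingsrud and Hirschowitz \cite{EH}.

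\begin{proposition}\label{extremal}
Define $s$ by $s^2\le2d<(s+1)^2$. If $q_{g,d}\ne0$, then
$$g\le1+kd-\binom{k+3}{3}\qquad\text{for }k=s-2\text{ and }k=s-1.$$
If $d=s(s+1)/2$, both bounds equal $g_s=1+s(s+1)(2s-5)/6$, and $q_{g_s,d}=1$.
\end{proposition}
\bpf Let $C$ be a solution, and put $Z=C\cap D$. The points are general, so $H^0(\cI_{Z/D}(k))=0$ for $k\le s-1$, and $H^1(\cI_{Z/D}(k))=0$ for $k\ge s$. From
$$0\to\cI_C(k-2)\to\cI_C(k)\to\cI_{Z/D}(k)\to0$$
we get $H^0(\cI_C(k))=0$ for $k\le s-1$, and $H^2(\cI_C(k))=0$ for $k\ge s-2$. For the two values of $k$ in the statement, $\chi(\cI_C(k))=-h^1(\cI_C(k))\le0$. This is the bound.

Suppose that $d=s(s+1)/2$ and $g=g_s$. Then $H^1(\cI_C(k))=0$ for these two values of $k$. The same holds for smaller $k$ by the exact sequence, and for larger $k$ because $\cI_C$ is $s$-regular. So there is a resolution
$$0\to\cO(-s-1)^{s}\to\cO(-s)^{s+1}\to\cI_C\to0.$$
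After restriction to $D$, its matrix consists of the linear syzygies among the sections of $\cI_{Z/D}(s)$. Linear forms on $D$ lift uniquely to $\PP^3$, so $Z$ determines $C$.

Conversely, a general matrix of this shape defines a smooth connected curve transverse to $D$. These curves form an open subset of the Hilbert scheme, of dimension at least $4d$. By the same argument they inject into $\operatorname{Sym}^{2d}D$, so they dominate it. \epf

For instance $q_{3,6}=q_{11,10}=q_{26,15}=q_{50,21}=1$. In low genus we can compare our two theorems with each other and with \cite{N}. Let $e_{a,b}$ be the number of integral curves of geometric genus one and bidegree $(a,b)$ through $2a+2b$ general points of $D$.

\begin{proposition}\label{low}
We have $q_{0,d}=n_{0,d}$ and $q_{1,d}=n_{1,d}-\sum_{a+b=d}e_{a,b}$.
\end{proposition}
\bpf Compute $\GW_{0,d}$ and $\GW_{1,d}$ using general points of $D$. An integral curve on $D$ of degree $c$ and geometric genus $\gamma$ contains at most $2c-1+\gamma$ of them. In case of equality it is a transverse solution on $D$ with immersed normalization \cite{V3}.

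Consider a stable map of genus at most one through the points. If its image has components both on and off $D$, then one intersection point of the latter with $D$ lies on the former. The image then contains at most $2d-1$ of the points, which is impossible. If no component lies on $D$, the image is one of the curves of Theorem \ref{main}, and it contributes \eqref{deg}.

If all components lie on $D$, the map is the normalization of one of the curves counted by $e_{a,b}$. Its normal bundle in $D$ and the normal bundle of $D$ are both pulled back from $\cO(2)$. The first has no section vanishing at the $2d$ points, so neither does the second. Hence this map contributes $1$ in genus one. \epf

The numbers $n_{0,d}$ are classical \cite{V1}. By \cite[Tables 7 and 8]{N}, we have $n_{1,4}=1$ and $n_{1,5}=42$. Also $e_{2,2}=1$, and $e_{2,3}=e_{3,2}=20$ is the number of nodal members of a general pencil of bidegree $(2,3)$. Propositions \ref{extremal} and \ref{low} now give the table below. The entry $q_{1,4}=1-1=0$ reflects the fact that a quadric section of an elliptic quartic is a complete intersection, and so is not a general set of eight points.

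\begin{center}
\begin{tabular}{|r|r|r|r|r|r|}
\hline
$d$ & 1 & 2 & 3 & 4 & 5\\ \hline
$g=0$ & 1 & 0 & 1 & 4 & 105\\ \hline
$g=1$ & 0 & 0 & 0 & 0 & 2\\ \hline
$g\ge2$ & 0 & 0 & 0 & 0 & 0\\ \hline
\end{tabular}

\medskip
Table 1. The numbers $q_{g,d}$ for $d\le5$.
\end{center}

\end{document}
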